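\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ee}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness of Floer homology]{A uniqueness theorem for Floer homology, and the integral Atiyah--Floer conjecture in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integral Floer homology of a pair of monotone Lagrangians is shown to be determined by the critical points, critical values and gradings of the perturbed action functionals. As an application we prove the Atiyah--Floer conjecture with integer coefficients for admissible $U(r)$ bundles of every rank.
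\end{abstract}
\maketitle

\section{Introduction}

This article shows that two Floer theories have the same homology once their functionals have the same critical points under enough perturbations. The question comes from gauge theory, as follows.

Taubes \cite{Ta} identified the Euler characteristic of the Chern--Simons function of a homology 3-sphere with an intersection number of character varieties. Himpel, Kirk and Lesch \cite{HKL} constructed the Calder\'on projector of the perturbed Hessian, and used it to recover the main step of that theorem, which compares spectral flow with a Maslov index. Bai \cite{Bai} has since treated $SU(n)$. Results of this kind match the generators and gradings of Floer's instanton complex \cite{Fl} with those of a Lagrangian intersection problem. The Atiyah--Floer conjecture \cite{At} asks for an isomorphism of the homology groups.

For admissible bundles there are no reducible flat connections, and both groups are defined. In rank two the conjecture was proved for mapping tori by Dostoglou and Salamon \cite{DS}, through an adiabatic limit, and for more general splittings by Daemi, Fukaya and Lipyanskiy \cite{DFL}, through an equation coupling instantons to holomorphic curves. In higher rank the two groups are due to Kronheimer and Mrowka \cite{KM} and to Wehrheim and Woodward \cite{WW}. Duncan \cite{Du1,Du2,Du3} began a program to compare them, establishing the equality of gradings and a compactness theorem.

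We show that the differentials need not be compared at all. A \emph{model} for a pair of Lagrangians is, roughly, a sequence of filtered Floer theories whose critical points and values converge to those of the symplectic action, for every perturbation in a certain non-local class (Definition \ref{model}). Nothing is assumed about the equation whose solutions the differential counts. Theorem \ref{unique} and Proposition \ref{lagmodel} give the main result.

\medskip
\noindent{\bf Theorem.} {\em Let $L_0,L_1$ be transverse closed Lagrangians in a closed symplectic manifold. Suppose that the space of paths from $L_0$ to $L_1$ is connected and has fundamental group $\zz$, with a generator of area $1$ and Maslov index $N\ge3$. Then all models for $(L_0,L_1)$ have isomorphic graded homology over $\zz$. If the pair is relatively spin, this homology is $HF_*(L_0,L_1;\zz)$.}
\medskip

It takes little more than the three-dimensional theory of \cite{Ta,HKL} to see that instanton homology is a model. In the next statement $L_i$ is the moduli space of projectively flat connections on $Y_i$. Admissible splittings are defined in Section \ref{application}; every admissible bundle has one.

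\medskip
\noindent{\bf Theorem \ref{AF}.} {\em Let $E$ be a Hermitian bundle of rank $r\ge2$ over a closed oriented 3-manifold with an admissible splitting $Y=Y_0\cup_\Sigma Y_1$. Then, up to an overall shift of the gradings,
\[ I_j(Y,E;\zz)\cong HF_{j\bmod 4}(L_0,L_1;\zz)\qquad\text{for all } j\in\zz/4r. \]}

This covers mapping tori, and the framed $U(r)$ instanton homology of every closed oriented 3-manifold. The isomorphism is one of graded groups, and we do not show that it is natural. Nor do we treat the original form of the conjecture, in which reducible connections occur.

The proof has three steps. First we perturb the action so that it becomes self-indexing. The perturbation is found by a duality argument in the manner of Sullivan \cite{Su}, combined with the superposition principle of Ambrosio and Trevisan \cite{AT}. Each differential is then the only one in some action window. Next we collapse this window onto a finite-dimensional manifold, obtained by the reduction of Amann and Zehnder \cite{AZ}. Finally, on that manifold the formal properties of a Floer theory force it to be simplicial homology. Non-local perturbations are related to ordinary Floer theory by folding a path into a product, a device used for delay equations in \cite{AFS}.

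\section{Basic set-up}

\subsection{The action functional}
Let $(M^{2d},\omega)$ be a closed symplectic manifold and $L_0,L_1$ transverse closed Lagrangians. Let $\Om$ be the space of $H^1$ paths $\ga:[0,1]\to M$ from $L_0$ to $L_1$. We assume throughout:
\begin{equation}\label{hyp}
\begin{gathered}
\Om\text{ is connected},\quad \pi_1\Om\cong\zz,\\
\text{and a generator has area $1$ and Maslov index $N\ge3$.}
\end{gathered}
\end{equation}
The action $\cA$ is defined on the universal cover $\widetilde\Om$ by $d\cA(\ga)\xi=\int\omega(\ga',\xi)\,dt$. Its critical points, the \emph{generators}, are the lifts of the points of $L_0\cap L_1$. They have a Maslov grading $\mu$, and $\mu-N\cA$ is invariant under deck transformations.

Fix a regular family $J_t$ of compatible almost complex structures \cite{FHS,Oh}. Vector fields along paths are measured with $\omega(\cdot,J_t\cdot)$, and $\|\cdot\|$ without a subscript is the $L^2$ norm. The negative gradient of $\cA$ is $V_0(\ga)=-J_t\ga'$. A non-constant holomorphic strip from $x$ to $y$ has $\mu(x)-\mu(y)\ge1$, and up to translation there are finitely many when equality holds.

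We use the $L^2$ and $C^0$ topologies on $\Om$. They agree on each set $\{\|\ga'\|\le C\}$, and these sets are compact.

\subsection{Perturbations}
Fix a large integer $k$. Let $\ee$ be the dual of a Sobolev space $\ee^*$ of functions on $[0,1]\times M$, of order so high that the Dirac mass $\delta_{(t,x)}\in\ee$ is a $C^k$ function of $(t,x)$. Define
\[ w:\Om\to\ee,\qquad w(\ga)=\int_0^1\delta_{(t,\ga(t))}\,dt. \]
This is an embedding for the $L^2$ topology, with precompact image. A \emph{perturbation} is a function $G:\ee\to\rr$ which is bounded in $C^k$, and we put
\[ f_G=\cA-G\circ w. \]
We say that $G=G'$ \emph{near} a set $Z$ of paths if they agree on a neighborhood of $w(Z)$.

The gradient of $G\circ w$ at $\ga$ is $\nabla H_t(\ga(t))$, where $H=dG(w(\ga))\in\ee^*$. It is uniformly bounded. Thus $\ga$ is critical exactly when it is a Hamiltonian chord of this $H$, and the critical set is compact modulo deck transformations. We call $G$ \emph{non-degenerate} if all critical points of $f_G$ are.

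Let $Z\subset\widetilde\Om$ be a compact set of critical points of $f_G$ with a common value $c$, which is open in the critical set. We call $G$ \emph{clean at} $Z$ if all critical points outside the translates of $Z$ are non-degenerate and have values outside $c+\zz$.

\begin{lemma}\label{clean}
If $G'=G$ near $Z$, there is a perturbation $G''\ge\max(G,G')$ which is clean at $Z$ and equals $G$ near $Z$.
\end{lemma}
\begin{proof}
Choose a neighborhood of $w(Z)$ on which $G=G'$ and which meets no other critical point. Let $\chi\ge0$ vanish near $w(Z)$ and equal $1$ outside this neighborhood. Put $G''=G+\chi\cdot(C+H)$, where $C$ is large and $H\in\ee^*$ is small and is cut off outside a large ball. Where $\chi>0$, the parameters $(C,H)$ move the value and the gradient in a dense set of directions. Now apply the Sard--Smale theorem.
\end{proof}

\subsection{Models}

\begin{defn}\label{model}
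A \emph{model} is a sequence of sets $\cX_m$ with maps $(w_m,\cA_m):\cX_m\to\ee\times\rr$, together with the following structure. Let $\cP$ be a compact convex subset of a finite-dimensional space of perturbations, and let $m$ be large, depending on $\cP$. Each $G\in\cP$ has a set of \emph{critical points} $x\in\cX_m$, some of which are called \emph{non-degenerate}. Both properties depend only on $dG$ near $w_m(x)$. The \emph{value} of $x$ is $f_G(x)=\cA_m(x)-G(w_m(x))$.

Given finitely many $G\in\cP$ with only non-degenerate critical points, one can choose $\zz$-graded complexes $C_m(G)$, freely generated over $\zz$ by the critical points, so that the following hold.
\begin{enumerate}
\item[(A1)] The differential strictly lowers values. We write $H_m^{(a,a')}(G)$ for the homology of the subquotient spanned by the critical points with values in $(a,a')$.
\item[(A2)] If $a<a'$, possibly infinite, are not critical values for any perturbation on the segment from $G$ to $G'$, then $H_m^{(a,a')}(G)\cong H_m^{(a,a')}(G')$ as graded groups.
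\item[(A3)] If $G\le G'$, there is a chain map $C_m(G)\to C_m(G')$ of degree zero which does not raise values. Suppose $f_G(x)=f_{G'}(y)$. Then its coefficient from $x$ to $y$ is $0$ if $x\ne y$, and is $\pm1$ if $x=y$ and $G=G'$ near $w_m(x)$.
\end{enumerate}
We also require convergence as $m\to\infty$.
\begin{enumerate}
\item[(A4)] The images of the critical points in $\ee\times\rr$ lie within $o(1)$ of the images under $(w,\cA)$ of the critical points in $\widetilde\Om$, uniformly for $G\in\cP$. If $G$ is non-degenerate and $m$ is large, this gives a bijection, and the critical points in $\cX_m$ are non-degenerate.
\item[(A5)] If $G$ is constant near a generator $x$, the corresponding critical point has degree $\mu(x)$.
\end{enumerate}
The \emph{homology} of the model is that of $C_m(0)$ for large $m$.
\end{defn}

Properties (A1)--(A3) are the usual consequences of the energy identity in a Floer theory. Continuation from $G$ to $G'$ raises values by at most $\sup(G-G')$. This gives (A2) after the segment has been cut into short pieces. For (A3), continuation along a monotone homotopy between points of equal value counts solutions of zero energy, and these are constant. The auxiliary perturbations needed for transversality are taken to be small and to vanish near the critical points. By compactness they do not affect these conclusions.

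We will verify (A4) by the following criterion. Suppose that the critical points modulo integer shifts of $\cA_m$ are the solutions $(x,H)\in L_0\times\ee^*$ of
\begin{equation}\label{scheme}
\phi_m(x,H)\in L_1,\qquad H=dG\bigl(w_m(x,H)\bigr),
\end{equation}
that each shift occurs once, and that transverse solutions are non-degenerate. Let $\ga$ be the orbit of $H$ starting at $x$. Suppose that $\phi_m\to\ga(1)$ and $w_m\to w(\ga)$ in $C^1$ on bounded sets of $(x,H)$, and that $\cA_m\to\cA$ modulo $\zz$ along convergent sequences of solutions. Then (A4) follows from compactness and the implicit function theorem.

\section{Uniqueness of the homology of a model}

\subsection{Lyapunov functions}
Let $K$ assign to each $\ga\in\Om$ a vector field along $\ga$. Assume that $\|K\|_\infty$ is bounded, that $K$ is continuous from $C^0$ to $L^2$, and that $\|K\|\le\frac12\|V_0\|$. Put $V=V_0+K$. A \emph{trajectory} is a $W^{1,2}_{\rm loc}$ map $u(s,t)$, with almost all slices $u(s)$ in $\Om$, such that $\partial_su=V(u(s))$. Its energy is $\frac12\int|du|^2$.

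\begin{lemma}\label{regular}
Trajectories lie in $W^{1,p}_{\rm loc}$ for all $p<\infty$. On an infinite end of finite energy they converge uniformly to a point of $L_0\cap L_1$. The action drops by $\int u^*\omega=\int\langle V_0,V\rangle\,ds$.
\end{lemma}
\begin{proof}
The energy $E(R)$ on a disc, or boundary half disc, of radius $R$ is at most $\int u^*\omega+CR^2$. Suppose it is small. For almost every $R$ at which the boundary curve is short, $\int u^*\omega$ agrees modulo $\zz$ with the area of a small cap, as one sees by smoothing $u$. Both numbers are small, so they are equal. The isoperimetric inequality gives $E(R)\le CRE'(R)+CR^2$, and this is trivially true when the boundary curve is not short. Morrey's lemma now gives a H\"older bound, and linear elliptic theory gives the $W^{1,p}$ bound. On an end of finite energy these bounds are uniform and most slices are short.
\end{proof}

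\begin{prop}\label{lyap}
Let $Z\subset\Om$ be an $H^1$-compact union of complete trajectories of finite energy, containing $L_0\cap L_1$. Let $G_*$ be a perturbation such that
\begin{enumerate}
\item $df_{G_*}(V)<0$ on $U\setminus Z$, for some $L^2$ neighborhood $U$ of $Z$;
\item $f_{G_*}$ drops strictly from one end to the other of every finite energy trajectory in $\Om\setminus Z$ whose ends tend to $Z$.
\end{enumerate}
Then there is a perturbation $G$, equal to $G_*$ near $Z$, with $df_G(V)<0$ on $\Om\setminus Z$.
\end{prop}
A trajectory which reaches $Z$ in finite time can be continued inside $Z$. So the drop in (2) is well defined by Lemma \ref{regular}.

\begin{proof}
For a perturbation $F$ write $VF=d(F\circ w)(V)$, and put
\[ \kappa=-df_{G_*}(V)=\langle V_0,V\rangle+VG_*. \]
The function $VF$ is continuous on each set $\{\|\ga'\|\le C\}$ and is $O(\|V_0\|)$. Hence $\kappa+VF$ is lower semicontinuous and bounded below, with compact sublevel sets. Shrink $U$ so that it is open and $\kappa>0$ on $\overline U\setminus Z$.

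Let $O_\epsilon$ be the $\epsilon$-neighborhood of $w(Z)$ and $\Om_\epsilon=\Om\setminus w^{-1}O_\epsilon$. If, for some small $\epsilon$, there is an $F$ vanishing on $O_\epsilon$ with $\kappa+VF>0$ on $\Om_\epsilon$, we take $G=G_*+F$. Suppose there is none. Then each such $F$ determines a non-empty compact set of probability measures on $\Om_\epsilon$ with $\int(\kappa+VF)\le0$. By the minimax theorem finitely many of these sets always meet, so all of them do. Scaling $F$, we obtain a measure $\nu_\epsilon$ with
\begin{equation}\label{closed}
\int\kappa\,d\nu_\epsilon\le0,\qquad\int VF\,d\nu_\epsilon=0.
\end{equation}
It must charge $\Om\setminus U$, and we rescale it to give this set mass $1$. Then $\int|\kappa|\,d\nu_\epsilon$ is bounded. Therefore so is the integral of $1+\|V_0\|^2$ over each fixed $\Om_{\epsilon'}$. Letting $\epsilon\to0$ gives a non-zero measure $\nu$ on $\Om\setminus Z$ with the same bounds, which satisfies \eqref{closed} for all $F$ vanishing near $Z$.

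Choose a positive continuous function $\eta$ of the distance to $Z$ with $\int\eta\,d\nu=1$. Choose perturbations $\chi_j$ which vanish near $Z$ and equal $1$ off $O_{1/j}$, and a dense sequence $H_l\in\ee^*$. The functions $\chi_j$ and $\chi_jH_l$ define an injection $\Theta:\Om\setminus Z\to\rr^\infty$. By \eqref{closed}, $\Theta_*(\eta\nu)$ is a stationary solution of the continuity equation with velocity $V\Theta/\eta$, and each component of this velocity is integrable.

The superposition principle \cite[Theorem 7.1]{AT} says that such a solution is the law, at every time in $[0,1]$, of a random absolutely continuous integral curve. Concatenating by conditioning on endpoints gives a random integral curve on $\rr$ whose law is invariant under integer shifts. It spends no time at $0$. Where it is non-zero it is a reparametrized trajectory in $\Om\setminus Z$, and approaching $0$ means approaching $Z$. By the ergodic theorem the time average of $\kappa/\eta$ exists and has expectation $\int\kappa\,d\nu\le0$.

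On any piece of a trajectory we have
\begin{equation}\label{cost}
\int\kappa\,ds\ge\tfrac12\int\|V_0\|^2ds-2\sup|G_*|.
\end{equation}
By recurrence, almost every curve either never meets $0$, or meets it at arbitrarily large positive and negative times. In the first case the time average is positive by \eqref{cost}. In the second case each excursion from $0$ has finite energy by \eqref{cost}, and contributes a positive amount by (2). Excursions contributing a definite amount recur with positive frequency, so the average is again positive. This is a contradiction.
\end{proof}

\begin{cor}\label{selfindex}
There is a perturbation $G^\natural$, constant near each point of $L_0\cap L_1$, such that $f^\natural=f_{G^\natural}$ satisfies $f^\natural(x)=\mu(x)/N$ for every generator and $df^\natural(V_0)\le-c_0\|V_0\|^2$ with $c_0>0$.
\end{cor}
\begin{proof}
Apply Proposition \ref{lyap} with $K=0$, $Z=L_0\cap L_1$, and $G_*=\cA(x)-\mu(x)/N$ near $x$. The inequality is clear near $Z$ and where $\|V_0\|$ is large. Elsewhere it follows by semicontinuity.
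\end{proof}

The gradient of $f^\natural$ is $O(\|V_0\|)$. Hence, if $\theta$ is small and $\|K\|\le\theta\|V_0\|$, then
\begin{equation}\label{robust}
df^\natural(V)<0\quad\text{away from }L_0\cap L_1.
\end{equation}

\subsection{Finite-dimensional reduction}
Fix an integer $i$. Let $\Ga\subset\widetilde\Om$ consist of the generators of degrees $i+1$ and $i$ and the slices of the holomorphic strips joining them. We may assume it is non-empty. By unique continuation \cite{FHS} it is a finite graph. It embeds in $\Om$, since $f^\natural$ varies by less than $1$ on it. As $\widetilde\Om$ is simply connected and infinite-dimensional, this embedding extends to an embedding of the cone on $\Ga$. Call the image $\Ga^+$. We identify a neighborhood of $\Ga^+$ with its lift.

Since $\Ga^+$ is contractible, we can choose unitary frames of $\ga^*TM$, continuously in $\ga\in\Ga^+$, which are tangent to $L_0$ and $L_1$ at the two ends. Finitely many components of $w$ give a map $\beta:\Om\to\rr^l$ with arbitrarily small fibers on $\Ga^+$. So these framed paths are uniformly approximated by a smooth family of smooth framed paths, parametrized by $b=\beta(\ga)$ and defined for $b$ near $\beta(\Ga^+)$. Moser's argument gives Darboux charts $\Phi_{b,t}$ on a ball of fixed radius in $\cc^d$, with these centers and frames, which carry $\rr^d$ to $L_0$ for $t=0$ and to $L_1$ for $t=1$.

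A path near $\Ga^+$ is thus $\Phi_b(z)$, where $z:[0,1]\to\cc^d$ has real endpoints. In these coordinates
\[ \cA=\tfrac12\langle Dz,z\rangle+\int_0^1h(b,t,z)\,dt,\qquad V_0=-\Lambda(b,t,z)\,(Dz+\nabla h), \]
where $D=\sqrt{-1}\,d/dt$. The symmetric matrix $\Lambda$ is as close to the identity as we wish on the paths in question. We extend $h$ to be compactly supported in $z$. Let $T(b,t,z)=\partial z/\partial b$, the derivative being taken with the path in $M$ fixed.

The eigenspaces of $D$ are $e^{\sqrt{-1}\pi jt}\rr^d$. Let $\Pi$ be the projection onto those with $|j|\le n$, and $\Pi^\perp=1-\Pi$. After the reflection $z(-t)=\overline{z(t)}$ it is a Fourier partial sum. So it is bounded on $L^4$ uniformly in $n$, and $\Pi z\to z$ uniformly on H\"older bounded sets.

Consider paths within $C^0$ distance $3\rho$ of $\Ga^+$. \emph{We choose the charts first, then $\rho$ small, then $n$ large.} Constants below are independent of $\rho$ and $n$. By compactness of $\Ga^+$,
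\begin{equation}\label{tails}
\|\Pi^\perp z\|_4+\|\Pi^\perp T\|_4\le C\rho.
\end{equation}
Extend $\beta(\Phi_bz)$ to all $z$ by a cut-off in the integrand. Given $\ga$, consider the equation
\[ b=\beta\bigl(\Phi_b\,\Pi\,\Phi_b^{-1}\ga\bigr). \]
Without $\Pi$ the right side would be the constant $\beta(\ga)$. By \eqref{tails} it is within $C\rho$ of this constant in $C^1$, so there is a unique solution $b=b(\ga)$ near $\beta(\ga)$. We always use this chart for $\ga$, and put $p=\Pi z$. The pair $(b,p)$ is a $C^k$ function of $w(\ga)$. Its level sets, the \emph{leaves}, are obtained by varying $\Pi^\perp z$ alone.

The gradient of $\cA$ along a leaf is $e=\Pi^\perp(Dz+\nabla h)$. For large $n$, the contraction principle shows that $e$ has exactly one zero $\hat z=p+\zeta(b,p)$ with given $(b,p)$, and that this zero is non-degenerate. Moreover $\|\zeta\|_\infty\le Cn^{-1/2}$, and the same bound holds for the derivative of $\zeta$ in a direction of unit $L^2$ length. With $y=z-\hat z$ we have $\|Dy\|\le2\|e\|$, whence
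\begin{equation}\label{yest}
\|y\|\le Cn^{-1}\|e\|,\qquad\|y\|_\infty\le Cn^{-1/2}\|e\|.
\end{equation}
The paths with $e=0$ form a finite-dimensional manifold $Q$. Let $\cN$ be the set of paths within $\rho$ of $\Ga^+$ with $\|y\|_\infty<\rho$. On $\cN$ define
\[ \pi(\ga)=\Phi_b(\hat z)\in Q,\qquad q=\cA-\cA\circ\pi. \]
If $g$ is a smooth function on $Q$, then near any compact subset of $Q$ the function $q+g\circ\pi$ has the form $f_G$. Its critical points there are those of $g$, and non-degeneracy is preserved.

Let $W$ be the vector field $\pi_*V_0$ on $Q$. Let $\widehat W$ be its lift to $\cN$ which keeps $y$ fixed, and put
\[ V'=-\Lambda e+\widehat W,\qquad K=\chi\cdot(V'-V_0),\qquad V=V_0+K. \]
Here $\chi$ is a $C^0$-continuous cut-off supported in $\cN$, equal to $1$ where both inequalities defining $\cN$ hold with $\rho/2$.

\begin{lemma}\label{estimates}
Given $\theta>0$, the charts and $\rho$ can be chosen so that for large $n$:
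\begin{enumerate}
\item $K$ is bounded and continuous, $\|K\|\le\theta\|V_0\|$, and $\|K\|_4\le\theta\|V_0\|_4$;
\item $|\langle K,\xi\rangle|\le o(1)\|V_0\|$ as $n\to\infty$, uniformly for $\ga$ and uniformly bounded $\xi$ in $L^2$-precompact sets;
\item $dq(V')\le-\frac14\|e\|^2$ on $\cN$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let hats denote values at $\hat z$, and let $v=D\hat z+\nabla h(\hat z)$, so that $v=\Pi v$. By \eqref{yest}, $Dz+\nabla h=e+v+O(n^{-1/2}\|e\|)$ in $L^4$. If $\dot b$ is the $b$-component of $W$, then $|\dot b|\le C\|v\|$, and the $p$-component of $W$ is $\Pi(-\hat\Lambda v+\hat T\dot b)$. Therefore
\[ V'-V_0=(\Lambda-\Pi\hat\Lambda)v+(\Pi\hat T-T)\dot b+O(n^{-1/2}\|V_0\|)\quad\text{in }L^4. \]
The term $\Lambda e$ has cancelled, so for fixed $n$ the difference is bounded and $C^0$-continuous. The first term equals $(\Lambda-1)v-\Pi(\hat\Lambda-1)v$. The second is $O(\rho\|v\|)$ by \eqref{tails}. This proves (1).

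On $L^2$-precompact sets we have $\hat z\to z$ uniformly in $L^2$. Hence $\Lambda\xi-\hat\Lambda\Pi\xi\to0$ and $\Pi\hat T-T\to0$, which proves (2).

For (3), note that
\[ q=\tfrac12\langle Dy,y\rangle+\int_0^1\bigl(h(\hat z+y)-h(\hat z)-\nabla h(\hat z)\cdot y\bigr)dt. \]
At fixed $y$ its derivative in $(b,p)$ is $O(\|y\|_\infty\|y\|)$. Since $\|v\|\le Cn$, \eqref{yest} gives $dq(\widehat W)=O(n^{-1/2}\|e\|^2)$. A general vector $\xi$ changes $y$ by $\Pi^\perp\xi+O((\rho+n^{-1/2})\|\xi\|)$, by \eqref{tails} and the bound on $d\zeta$. So $dq(-\Lambda e)\le-\frac12\|e\|^2$.
\end{proof}

Let $\Ga'$ consist of the generators of degrees $i+1$ and $i$ and the slices of all finite energy $V$-trajectories joining them. By \eqref{robust} the non-constant ones go from degree $i+1$ to degree $i$.

\begin{lemma}\label{confine}
If $\theta$ is small and $n$ is large, then $\chi=1$ near $\Ga'$, and $\Ga'$ is a compact isolated invariant set of $W$ in $Q$. It lies in one component of $Q$, and all loops in a neighborhood of it contract in $Q$.
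\end{lemma}
\begin{proof}
Let $n\to\infty$ and let $u_n$ be such trajectories, between fixed generators with action difference $\Delta$. Their energies are at most $(1+C\theta)\Delta$. The maps $s\mapsto u_n(s)$ are uniformly H\"older into $L^2$, and their values lie in an $L^2$-precompact set. They spend a bounded time outside any neighborhood of $L_0\cap L_1$. Every weak $W^{1,2}$ limit of translates of $u_n$ is holomorphic, by Lemma \ref{estimates}(2), and non-constant strips have energy bounded below. So a subsequence converges, slice by slice in $L^2$, to a finite chain of holomorphic strips with the same endpoints in $\Om$.

The area of the chain is $\Delta+j$ for an integer $j$, and $j\le0$ if $\theta$ is small. Its index is $1+Nj$, which must be positive. Hence $j=0$, the chain is a single strip of $\Ga$, and the energy lost in the limit is at most $C\theta\Delta$.

Next we bound $\|du_n\|_4$. If $u=u_n$ has small oscillation on a disc or half disc $B_{2R}$, the elliptic estimate is
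\[ \|du\|_{4,B_R}\le C\|K\|_{4,B_{2R}}+CR^{-1/2}\|du\|_{2,B_{2R}}, \]
where $C$ depends only on $M,L_0,L_1,J$. Applied on the ends it shows that $\|du\|_4$ is finite, because $K$ is bounded and square integrable. Suppose $\|du_n\|_4\to\infty$. Take $R=\epsilon_0\|du\|_4^{-2}$, with $\epsilon_0$ so small that the estimate applies on every disc of this size. Summing fourth powers over a covering gives
\[ \|du\|_4^4\le C\theta^4\|du\|_4^4+C\epsilon_0^{-2}\|du\|_4^4\,\|du\|_2^2\,\max\|du\|_{2,B_{2R}}^2. \]
So an amount of energy independent of $\theta$ concentrates on discs of radius tending to $0$. For small $\theta$ this contradicts the previous paragraph.

Thus the paths in $\Ga'$ are uniformly H\"older, and approach $\Ga$ in $C^0$ as $n\to\infty$. On such paths $\|y\|_\infty\to0$, so $\chi=1$ near $\Ga'$. By Lemma \ref{estimates}(3), $q$ is monotone along each $u_n$. It vanishes at both ends, so $e=0$ and $u_n$ is an orbit of $W$. Conversely, a complete orbit of $W$ in a small compact neighborhood of the closure of $\Ga'$ has finite energy, so it belongs to $\Ga'$. Hence $\Ga'$ is compact and isolated.

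Finally, points and loops near $\Ga'$ can be moved into the graph $\Ga$ through uniformly H\"older paths near $\Ga$, and then to the vertex of the cone $\Ga^+$. For large $n$ this takes place in $\cN$, and we apply $\pi$.
\end{proof}

From now on $\theta$ and $n$ are fixed. We use a pair of functions of the kind introduced in \cite{WY}. Let $\phi_s$ be the flow of $W$, cut off outside a larger compact set than an isolating neighborhood of $\Ga'$. Let $\psi\ge0$ be smooth and vanish exactly on that neighborhood. Put
\[ \ell_\pm=\int_0^\infty e^{-s-s^2}\,\psi\circ\phi_{\mp s}\,ds,\qquad g_0=\ell_+^2-\ell_-^2. \]
Near $\Ga'$ the common zero set of $\ell_\pm$ is $\Ga'$. Integration by parts gives $W\ell_+\le-\ell_+$ and $W\ell_-\ge\ell_-$ there. Hence $Wg_0<0$ off $\Ga'$, and $|dg_0|^2=o(|Wg_0|)$ as one approaches $\Ga'$. Set
\[ a=(i-\tfrac12)/N,\qquad c=(i+\tfrac12)/N,\qquad a'=(i+\tfrac32)/N. \]

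\begin{prop}\label{collapse}
For every $\lambda>0$ there is a perturbation $G_\lambda$, clean at $\Ga'$, with $f_{G_\lambda}=c+q+\lambda g_0\circ\pi$ near $\Ga'$. Its only critical points with values in $[a,a']$ are those of $\Ga'$. No perturbation on the segment from $G^\natural$ to $G_\lambda$ has $a$ or $a'$ as a critical value.
\end{prop}
\begin{proof}
Let $Z$ be the union of $L_0\cap L_1$ and the image of $\Ga'$. Define $G_*$ by the stated formula near $\Ga'$, and let it equal $G^\natural$ near the remaining points of $Z$. On paths $C^0$-close to $\Ga'$,
\[ df_{G_*}(V)\le-\tfrac14\|e\|^2+\lambda Wg_0+C\lambda|dg_0|\,\|e\|, \]
which is negative off $\Ga'$. Where $\|\ga'\|$ is large, $df_{G_*}(V)<0$ in any case. The remaining paths which are $L^2$-close to $\Ga'$ are $C^0$-close. This gives hypothesis (1) of Proposition \ref{lyap}.

Lift a trajectory as in hypothesis (2). Its ends do not lie in the same translate of $\Ga'$, since it would then extend to a trajectory in that translate. Now $f^\natural$ drops along it by \eqref{robust}. On the lift of $Z$, the function $f_{G_*}$ is obtained from $f^\natural$ by collapsing the integer translates of $[i/N,(i+1)/N]$ to their midpoints. So $f_{G_*}$ drops as well.

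Let $G_\lambda$ be given by Proposition \ref{lyap}. Before the end of the segment, the functional strictly decreases along $V$ except at the generators, and the values of these do not cross $a$ or $a'$.
\end{proof}

\subsection{A model on a finite-dimensional manifold}
Choose a compact connected submanifold $P\subset Q$ of codimension $0$ with $\Ga'$ in its interior, so large that loops near $\Ga'$ contract in $P$. Let $g_*$ vanish on $P$ and have positive outward derivative on an exterior collar. By Lemma \ref{clean} there is a perturbation $G_P$, clean at $P$, with $f_{G_P}=c+q+g_*\circ\pi$ near $P$.

Let $\cG$ be the convex set of smooth functions near $P$ with positive outward derivative on $\partial P$. For $g\in\cG$ put
\[ G_g=G_P-\lambda\,\chi_P\cdot(g\circ\pi), \]
where $\chi_P\ge0$ is a cut-off on $\ee$ equal to $1$ near $w(P)$. For small $\lambda$, the critical points of $G_g$ with values near $c$ are the critical points of $g$ in $P$, with values $c+\lambda g$. This is uniform on compact subsets of $\cG$.

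Fix a model. We shall use finitely many Morse functions $g\in\cG$ and the segments between them. We take $\lambda$ small and then $m$ large. Let $C(g)$ be the subquotient of $C_m(G_g)$ with values near $c$, and measure values in the units of $g$. These complexes inherit (A1) and (A2), and for $g\ge g'$ there is a map $C(g)\to C(g')$ as in (A3).

\begin{prop}\label{simplicial}
Let $g\in\cG$ be Morse, and let $\alpha_-<\alpha_+<\min_{\partial P}g$ be regular values. Put $P_\pm=\{g\le\alpha_\pm\}$. Then the homology of $C(g)$ in the window $(\alpha_-,\alpha_+)$ is, up to a shift, $H_*(P_+,P_-;\mathcal L)$ for some local system $\mathcal L$ on $P$ with fiber $\zz$.
\end{prop}
\begin{proof}
Triangulate $P$ so that $P_\pm$ are subcomplexes. The associated handle decomposition gives a Morse function $\varphi\in\cG$, large on $\partial P$, and a gradient-like field. There is one critical point for each simplex $\sigma$, with index and value $\dim\sigma$. In adjacent dimensions there is a single transverse orbit from $\sigma$ to each of its facets, and there are no others.

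We can change the critical values in any way compatible with the face relation, keeping the field and changing $\varphi$ only by constants near the critical points \cite[Theorem 4.1]{Mi}. If values are only raised, the new function $\varphi'$ may be taken $\ge\varphi$. To see this, replace it by $\varphi+\psi(\varphi'-\varphi)$, where now $\psi$ vanishes on $(-\infty,0]$ and $0\le\psi'\le1$. The same applies to lowering.

By (A4) the values in the model differ from these values by small errors. The error at a given simplex is the same for all the rearranged functions. We remove the errors by adding to all our perturbations one small function which is constant near each critical point.

Let $\dim\sigma=j+1$ and $\dim\sigma'=j$. Raise the other $(j+1)$-simplices by $\frac12$ to get $\varphi_1\ge\varphi$. Then lower the other $j$-simplices by $\frac12$ to get $\varphi_2\le\varphi_1$. Consider the maps from $C(\varphi_1)$ to $C(\varphi)$ and $C(\varphi_2)$. By (A3), each sends $\sigma$ to $\pm\sigma$ plus terms of value at most $j$, whose boundaries do not involve $\sigma'$. Among the generators of value at most $j$, only $\sigma'$ has an image involving $\sigma'$, with coefficient $\pm1$. Hence the coefficient $\langle\partial\sigma,\sigma'\rangle$ is the same, up to sign, in all three complexes.

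The window $(j-\frac14,j+\frac54)$ of $\varphi_2$ contains only $\sigma$ and $\sigma'$. If $\sigma'$ is a facet of $\sigma$, they can be cancelled by a change inside this window \cite[Theorem 5.4]{Mi}. Then (A2) shows that the window is acyclic, so the coefficient is $\pm1$. Otherwise their values can be made equal. Then (A1) and (A2) show that the window has homology $\zz^2$, so the coefficient is $0$.

Since $P$ is connected, it follows that the degree of $\sigma$ is $\dim\sigma$ plus a constant. So in $C(\varphi)$ the boundary of each simplex is a sum of its facets with signs. The signs on the edges define a parallel transport. It is trivial around triangles because $\partial^2=0$, and so defines a local system $\mathcal L$. If $\dim\sigma\ge2$, then $\partial\sigma$ is a cycle with unit coefficients on the boundary sphere of $\sigma$, and there is only one such cycle up to sign. By induction on dimension, $C(\varphi)$ is the simplicial complex $C_*(P;\mathcal L)$.

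Now raise all simplices outside $P_+$ above $\dim P+1$, and then lower those in $P_-$ below $-1$. Call the result $\varphi_3$. The maps in (A3) preserve degree, and $\varphi$ is constant on the generators of each degree. It follows that the window $(-\frac12,\dim P+\frac12)$ of $C(\varphi_3)$ is $C_*(P_+,P_-;\mathcal L)$. The sublevel sets bounding this window are the handlebodies of $P_\pm$. Composing all these functions with one isotopy of $P$ and one affine map of $\rr$, we may assume that they are $P_\pm$, at the levels $\alpha_\pm$. These levels then stay regular along the segment from $\varphi_3$ to $g$, and (A2) completes the proof.
\end{proof}

\subsection{The uniqueness theorem}

\begin{thm}\label{unique}
Under hypothesis \eqref{hyp}, any two models have isomorphic graded homology.
\end{thm}
\begin{proof}
By (A2) the homology is that of $C_m(G^\natural)$. By (A4) and (A5) this complex has the generators as a basis, graded by $\mu$. So its homology is determined by the Smith normal forms of the maps $\partial:C_{i+1}\to C_i$. The Smith form of this map is determined by the ungraded group
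\[ \ker\partial\oplus\operatorname{coker}\partial=H_m^{(a,a')}(G^\natural). \]
We compute this group without reference to the model.

Choose $g\in\cG$, positive on $\partial P$ and equal to $g_0$ near $\Ga'$, whose other critical points are non-degenerate with non-zero values. Let $\epsilon>0$ be small. Apply Proposition \ref{simplicial} to a Morse approximation of $g$, with $\alpha_\pm=\pm\epsilon$. This fixes $\lambda$.

The perturbations $G_g$ and $G_\lambda$ are clean at $\Ga'$, and we may take them to agree near $\Ga'$. Lemma \ref{clean} gives a third such perturbation $G''$ which dominates both. Add to all three the same small function, supported where they agree, to make them non-degenerate. In a narrow window about $c$ they then have the same critical points with the same values. On this window the two maps to $C_m(G'')$ given by (A3) are triangular with diagonal entries $\pm1$. Hence they are isomorphisms.

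Combining this with (A2) and Propositions \ref{collapse} and \ref{simplicial}, we get
\[ H_m^{(a,a')}(G^\natural)\cong H_*\bigl(\{g\le\epsilon\},\{g\le-\epsilon\};\mathcal L\bigr). \]
The only critical points of $g$ between these levels are those of $\Ga'$. By excision, the right side depends only on the restriction of $\mathcal L$ to a small neighborhood of $\Ga'$. This restriction is trivial by the choice of $P$, so the group is independent of the model.

The windows for $i$ and $i+N$ use the same perturbations. Thus one lower bound on $m$ serves for all $i$.
\end{proof}

\begin{prop}\label{lagmodel}
If $(L_0,L_1)$ is relatively spin, there is a model with homology $HF_*(L_0,L_1;\zz)$.
\end{prop}
\begin{proof}
Give $(M\times M)^m$ the form $\omega\oplus(-\omega)$ on each factor and coordinates $(x_l,x_l')$. Consider the Lagrangians
\[ \mathbb L=\{x_1\in L_0,\ x_l'=x_{l+1},\ x_m'\in L_1\},\qquad \mathbb D=\{x_l=x_l'\}. \]
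A path from $\mathbb L$ to $\mathbb D$ unfolds to a path from $L_0$ to $L_1$. This identifies the path spaces, actions, gradings and determinant lines. So the Floer complexes of $(\mathbb L,\mathbb D)$ are defined over $\zz$ \cite{Oh,FOOO}. For the product almost complex structure made from $2m$ consecutive pieces of $J_t$, holomorphic strips unfold too. Hence the homology is $HF_*(L_0,L_1)$.

Fix a Weinstein neighborhood of the diagonal in $M\times M$, and let $y_l\in M$ be the base point of $(x_l,x_l')$. Put $w_m=\frac1m\sum_l\delta_{(l/m,y_l)}$. To $G$ associate the Hamiltonian $G(w_m)$, multiplied by a fixed non-negative cut-off in each factor. This assignment is affine and preserves order, so (A1)--(A3) hold, and (A5) is clear.

For large $m$ a chord ending on $\mathbb D$ stays in a cotangent fiber, moving a distance $O(1/m)$ in each factor. Its value is therefore $\cA_m-G(w_m)$, where $\cA_m$ is the action of the unfolded path. Its initial point satisfies
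\[ x_l'=x_l+\tfrac1mX_H(l/m,x_l)+O(m^{-2}),\qquad H=dG(w_m), \]
smoothly in $(x_l,H)$. This is a consistent one-step scheme for the flow of $H$. So the chords are described by \eqref{scheme}, and (A4) holds.
\end{proof}

\section{An application}\label{application}

Let $Y$ be a closed connected oriented 3-manifold and $E$ a Hermitian bundle of rank $r\ge2$. All connections induce a fixed connection on $\det E$, gauge transformations have determinant one, and ``flat'' means projectively flat. The bundle is \emph{admissible} if its degree on some surface is prime to $r$. Its instanton homology $I_*(Y,E;\zz)$ is then defined, and is relatively $\zz/4r$-graded \cite{KM}.

An \emph{admissible splitting} is a decomposition $Y=Y_0\cup_\Sigma Y_1$ such that:
\begin{enumerate}
\item every component of $Y_0$ and $Y_1$ is a compression body with connected non-empty negative boundary, possibly a product;
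\item the degree of $E$ on each component $\Sigma_j$ of $\Sigma$ is prime to $r$;
\item no $\Sigma_j$ is a sphere, and at most one is a torus.
\end{enumerate}
The components are arranged in a circle. To construct such a splitting for an admissible bundle, cut $Y$ along a connected surface of genus at least two and degree prime to $r$, and take a Heegaard splitting of the resulting cobordism.

We recall some facts from \cite{AB,WW}. The moduli space $M_j$ of flat connections on $\Sigma_j$ is a closed simply connected symplectic manifold. It is a point if $\Sigma_j$ is a torus. Otherwise $\pi_2M_j=\zz$, and the generator has Chern number $2$. The flat connections on a compression body form an embedded Lagrangian in the product of the moduli spaces of its two boundary components. It fibers over the moduli space of the negative boundary, with fiber a product of copies of $SU(r)$, one for each 1-handle. Taking products gives simply connected Lagrangians $L_0,L_1$ in $M=\prod M_j$.

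Normalize the Chern--Simons function $cs$ so that gauge transformations change it by arbitrary integers. Scale $\omega$ so that $r\,cs$ restricts to $\cA$ on connections which are flat on $Y_0$, on $Y_1$, and on each slice of a collar $\Sigma\times[0,1]$. The generators of the groups $\pi_2M_j$ then have area $1$. In
\[ \pi_1\Om=\pi_2M/(\pi_2L_0+\pi_2L_1) \]
the generators of neighboring factors are identified. By (3) they are all identified, so \eqref{hyp} holds with $N=4$.

The pair is relatively spin. Indeed each $M_j$ is spin, and the vertical tangent bundle of the fibration above is a sum of copies of the universal adjoint bundle, one for each handle. So $\sum_j\operatorname{genus}(\Sigma_j)\,w_2(\operatorname{ad}_j)$ is a background class, where $\operatorname{ad}_j\to M_j$ is that bundle at a point of $\Sigma_j$.

\begin{thm}\label{AF}
For an admissible splitting, up to an overall shift of the gradings,
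\[ I_j(Y,E;\zz)\cong HF_{j\bmod4}(L_0,L_1;\zz)\qquad\text{for all }j\in\zz/4r. \]
\end{thm}

Flat connections on the $\Sigma_j$ are irreducible. Therefore the real and imaginary parts of the traces of finitely many loops give an embedding $\tau:M\to\rr^\nu$. Represent these loops by disjoint solid tori in the interior of a \emph{slab} $\Sigma\times[0,1]$. For a connection $A$ on the slab, let $\bar\tau(A)\in\rr^\nu$ be the vector of traces of holonomy, averaged over the cross sections of the solid tori as in \cite{Ta} and \cite[Section 2.4]{HKL}.

\begin{lemma}\label{slab}
Let $v\in\rr^\nu$ be small. The solutions on the slab of the critical point equation of $r\,cs-v\cdot\bar\tau$ are flat near the boundary. Modulo gauge they form a transversely cut out manifold, which restriction to the bottom identifies with $M$. Restriction to the top is a symplectomorphism $\psi_v$, smooth in $v$, and
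\[ \psi_v=\operatorname{id}+X_{v\cdot\tau}+O(|v|^2),\qquad\bar\tau=\tau+O(|v|). \]
Replacing a solution by a nearby connection with the same boundary values, flat on each slice, changes $cs$ by $O(|v|^2)$.
\end{lemma}
\begin{proof}
For $v=0$ the solutions are pulled back from $\Sigma$, and their adjoint cohomology vanishes in degrees $0$ and $2$. The implicit function theorem and Uhlenbeck compactness give a smooth family of solutions containing all of them. Pair the linearized equation with a second infinitesimal solution and apply Stokes' theorem. At fixed $v$ this shows that $\psi_v$ is symplectic. Differentiating in $v$ at $0$, it shows that the derivative of $\psi_v$ is the Hamiltonian field of $v\cdot\tau$. Finally, the two connections in the last statement can be taken within $O(|v|)$ in $C^1$ of one flat connection, and their difference vanishes on the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AF}]
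The fields $X_{v\cdot\tau}$ span $TM$. So we can make $L_0$ and $L_1$ transverse by adding to $Y_1$ a slab with a small generic $v$. This moves $L_1$ by a Hamiltonian isotopy, since $M$ is simply connected. We include this fixed perturbation in $cs$ from now on.

Divide the collar of $\Sigma$ into $m$ slabs, with trace functions $\bar\tau_1,\dots,\bar\tau_m$. Extend the map $(t,\tau(x))\mapsto\delta_{(t,x)}$ to a compactly supported $C^k$ map $\tilde\delta:[0,1]\times\rr^\nu\to\ee$. Let $\cX_m$ be the space of connections on $Y$ modulo the gauge transformations which preserve $cs$, and put
\[ \cA_m=r\,cs,\qquad w_m(A)=\frac1m\sum_{l=1}^m\tilde\delta\bigl(l/m,\bar\tau_l(A)\bigr). \]
We claim that the instanton complexes of $\cA_m-G\circ w_m$ form a model.

The function $G\circ w_m$ is a function of finitely many averaged traces, which is the type of perturbation used in \cite{Ta}. Its gradient is a linear combination of the gradients of these traces, and the coefficients are bounded differentiable functions of the traces. It therefore obeys the estimates on holonomy perturbations which underlie the construction of instanton homology in \cite{Fl,Do,KM}. We obtain complexes satisfying (A1)--(A3), whose homology is $I_*(Y,E;\zz)$ with its grading lifted to $\zz$. Here $m$ is fixed, and no estimate on instantons which is uniform in $m$ is needed.

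Let $A$ be a connection and $H=dG(w_m(A))$. Then $A$ is critical exactly when it defines points of $L_0$ and $L_1$ on the two sides and, on the $l$-th slab, solves the equation of Lemma \ref{slab} with
\[ v_l=\frac1m\,\nabla_y\langle H,\tilde\delta(l/m,y)\rangle\Big|_{y=\bar\tau_l(A)}. \]
Given $H$ and the restriction to the bottom of the slab, this determines $v_l=O(1/m)$ by the contraction principle. By Lemma \ref{slab}, passing through the slabs is a consistent one-step scheme for the flow of $H$. So the critical points satisfy equations of the form \eqref{scheme}. The pieces are transversely cut out and the connections on $\Sigma$ are irreducible. Hence, by the Mayer--Vietoris argument, the kernel of the Hessian is the kernel of the linearization of \eqref{scheme}. The last part of Lemma \ref{slab} shows that $\cA_m$ differs from the action of the interpolating path by $O(1/m)$, modulo $\zz$.

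A solution of \eqref{scheme} determines $A$ up to gauge and a gluing parameter in the center $\zz/r$, because the pieces are arranged in a circle. A generator of this $\zz/r$ changes $cs$ by $\pm\deg(E|_{\Sigma_j})/r$ modulo $\zz$. As the degree is prime to $r$, the points of $\cX_m$ over one solution take each value of $\cA_m$ in a coset of $\zz$ exactly once. This proves (A4).

If $G$ is constant near a generator, the corresponding critical point and its Hessian are those of $cs$. So (A5) says that spectral flow equals Maslov index. In rank $r$ this is Duncan's index relation \cite{Du2}. It also follows, with our perturbation in $Y_1$, from the argument of \cite[Section 4]{HKL}. That argument uses the continuity of the perturbed Calder\'on projector, the irreducibility of flat connections on $\Sigma$, and the fact that the moduli spaces of the two sides are regular and embed in $M$. All three hold here.

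The claim is proved, and Theorem \ref{unique} and Proposition \ref{lagmodel} give the isomorphism.
\end{proof}

We note two special cases. If $Y_0$ and $Y_1$ are products over a surface of genus at least two, then $L_0$ is a diagonal and $L_1$ is a graph. This extends the isomorphism of \cite{DS} to all coprime ranks and degrees. If $X$ is any closed oriented 3-manifold with a Heegaard surface $S$ of positive genus, then $X\#T^3$ has an admissible splitting along $T^2\sqcup(S\#T^2)$. So the framed $U(r)$ instanton homology of $X$ is isomorphic, over the integers, to the Floer homology of the two handlebody Lagrangians in the moduli space of $S\#T^2$.

\end{document}
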